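\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Eis}{{\rm Eis}}
\newcommand{\Nm}{{\rm Nm}}
\newcommand{\per}{{\rm per}}
\newcommand{\sign}{{\rm sign}}
\newcommand{\proof}{\noindent{\it Proof. }}
\def\sq{\hfill$\Box$\medskip}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\def\ga{{\mathfrak a}}
\def\gb{{\mathfrak b}}
\def\go{{\mathfrak o}}
\def\gs{{\mathfrak s}}
\def\hA{{\mathscr A}}
\def\hC{{\mathscr C}}
\def\hG{{\mathscr G}}
\def\hH{{\mathscr H}}
\def\hM{{\mathscr M}}
\def\hP{{\mathscr P}}

\begin{document}

\title{Denominators of Shintani Cocycles on $\SL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
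\maketitle

\begin{abstract}
\noindent
We determine the group of periods of the Shintani cocycle on $\SL_n(\Z)$ for every $n\ge2$.
In degree $k\ge 1$, with $n+k$ even, the normalized Eisenstein class has denominator equal to the numerator of $\zeta(1-n-k)$.
For $nr$ even, the values at $1-r$ of the partial zeta functions of totally real orders of degree $n$ generate $J^{-1}\Z$, where $J$ is the denominator of $\zeta(1-nr)$.
These results extend theorems of Harder and of Bekki and Sakamoto for $n=2$.
We also prove a converse to the Kummer congruences for these values.
\end{abstract}
\bigskip

\noindent
2020 Mathematics Subject Classification: 11F75, 11F67, 11R42.

\section{Introduction}

Let $\go$ be an order in a totally real field of degree $n\ge2$, and let $A$ be a narrow class of invertible $\go$-ideals. The partial zeta function
$$
 \zeta_\go(A,s)=\sum_{\gb\in A,\ \gb\subset\go}\Nm(\gb)^{-s}
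$$
takes a rational value at $s=1-r$ for each integer $r\ge1$. This value is zero if $nr$ is odd. The cocycles of Sczech \cite{sczech}, Solomon \cite{sol} and Hill \cite{hill} express such values, for all fields of degree $n$ at once, as periods of one cohomology class. We shall find the exact integral structure of this class and of the values.

For even $w\ge2$, let $J_w$ be the denominator of $\zeta(1-w)$. Thus $v_p(J_w)=1+v_p(w)$ if $p-1$ divides $w$, and $v_p(J_w)=0$ otherwise.

\begin{theorem}\label{zeta}
Fix $n\ge2$ and $r\ge1$ with $nr$ even. As $\go$ runs over the totally real orders of degree $n$, and $A$ over their narrow classes, the numbers $\zeta_\go(A,1-r)$ generate the group $J_{nr}^{-1}\Z$.
\end{theorem}

Let $\hP_k$ be the module of forms of degree $k$ in $\Z[x_1,\ldots,x_n]$. For $k\ge1$, the degree $k$ part of the Shintani cocycle gives a class
$$
 \Eis_k\in H^{n-1}\big(\SL_n(\Z),\Hom(\hP_k,\Q)\big),
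$$
defined in \S3. When $w=n+k$ is even, its period on the unipotent torus at the cusp is $\pm\zeta(1-w)$. The \emph{denominator} of a rational class is its least positive multiplier into the image of the integral cohomology.

\begin{theorem}\label{harder}
Let $n\ge2$ and $k\ge1$, with $w=n+k$ even. The periods of $\Eis_k$ on $H_{n-1}(\SL_n(\Z),\hP_k)$ form the group $J_w^{-1}\Z$. Equivalently, the denominator of $\Eis_k/\zeta(1-w)$ is the numerator of $\zeta(1-w)$.
\end{theorem}

The same method shows that, under the following hypotheses, the Kummer congruences are the only linear congruences that hold for all orders.

\begin{theorem}\label{kummer}
Let $p\nmid n$ be a prime, and let $r_0$ be an integer such that $nr_0$ is even and not divisible by $p-1$. Let $h(y)=\sum b_ry^{r-1}\in\Q_p[y]$, where $r$ runs over integers $r\ge2$ with $r\equiv r_0\bmod p-1$. Then
$$
 \sum_r b_r\,\zeta_\go(A,1-r)\in\Z_p\quad\hbox{for all $\go$ of degree $n$ and all $A$}
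$$
if and only if $h(\Z_p)\subset\Z_p$.
\end{theorem}

For $n=2$, Theorem \ref{harder} is due to Harder \cite{harder}. Bekki and Sakamoto \cite{bs,bs2} gave a complete proof of it, and proved Theorem \ref{zeta} for $n=2$, $r\ge2$. Upper bounds for denominators in all degrees are classical \cite{cn,dr}. The difficulty is to show that they are sharp. In particular, one must produce a period prime to $p$ even when $p$ divides $\zeta(1-w)$.

In outline, we evaluate the cocycle on the units of the Ankeny--Brauer--Chowla orders \cite{abc}. The result is an alternating sum of $(n-1)!$ higher dimensional Dedekind sums. A Fourier transform in the parameters of the order turns each of these into a combination of products of Dirichlet $L$-values. We use Euler factors at auxiliary primes to remove all the products but one. That one is non-zero modulo $p$ by a theorem of Washington.

The results we quote are collected in \S2, and the cocycle is set up in \S3. We treat the primes dividing $J_w$ in \S4 and the other primes in \S5. In \S6 we compare with earlier work.

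\section{Special values of $L$-functions}

\paragraph{1. Zeta functions of lattices.}
Let $V$ be an oriented $\Q$-vector space of dimension $n$, and $K$ a field of characteristic zero, enlarged by roots of unity when needed. A \emph{test function} is a function $\varphi:V\to K$ supported on a lattice and periodic modulo a lattice.

If $V=F$ is a totally real field, and $G$ is a finite index group of totally positive units preserving $\varphi$, put
$$
 \zeta_G(\varphi,s)=\sum_{x\gg0\bmod G}\varphi(x)\Nm(x)^{-s}.
$$
Let $\go^\times_+$ be the group of totally positive units of $\go$. For an invertible ideal $\ga$,
\begin{equation}\label{ideal}
 \zeta_{\go_+^\times}(1_\ga,s)=\Nm(\ga)^{-s}\zeta_\go([\ga^{-1}],s).
\end{equation}
Since $\ga$ is locally principal, the form $\Nm(x)/\Nm(\ga)$ has integer coefficients on $\ga$.

\paragraph{2. Shintani's formula.}
Let $R=\prod_{k\ge0}R_k$ with $R_k={\rm Sym}^kV\otimes K$. For $x\in V$ we have $e^x\in R$, and we pair $R$ with polynomials on $V$ by $\langle e^x,P\rangle=P(x)$.

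Call $Q\in V_\R$ \emph{generic} if it lies in no rational hyperplane. Let $v_1,\ldots,v_n$ be independent vectors in a lattice $L$, spanning a parallelotope $\Pi$. Let $\Pi^Q$ be the set of $x$ with $x-\epsilon Q\in\Pi$ for small $\epsilon>0$. For a finite order character $\xi$ of $L$ with all $\xi(v_i)\ne1$, define
$$
 \Phi^Q(\xi;v_1,\ldots,v_n)=\sign\det(v_1,\ldots,v_n)\,
 \frac{\sum_{x\in L\cap\Pi^Q}\xi(x)e^x}{\prod_i(1-\xi(v_i)e^{v_i})}\in R.
$$
For dependent vectors put $\Phi^Q=0$. Given commuting automorphisms $u_1,\ldots,u_{n-1}$ of $L$, a vector $v\in L$ and $\sigma\in S_{n-1}$, write
$$
 v_{\sigma,j}=u_{\sigma(1)}\cdots u_{\sigma(j)}v,\qquad v_\sigma=(v_{\sigma,0},\ldots,v_{\sigma,n-1}).
$$

Suppose that $V=F$, and that the $u_i$ are a basis of a group $G$ as above, preserving $L$ and $\xi$. Suppose that $v\gg0$, that $\xi(v)\ne1$, and that $-Q$ is a coordinate vector of $F\otimes\R=\R^n$. The cones on the $v_\sigma$ then form a signed fundamental domain for $G$ \cite{ddf,cdg}. Shintani's evaluation of cone zeta functions \cite{shintani,cn} gives
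\begin{equation}\label{shintani}
 \zeta_G(\xi1_L,1-r)=\pm\sum_\sigma\sign(\sigma)\,\langle\Phi^Q(\xi;v_\sigma),\Nm^{r-1}\rangle .
\end{equation}
The sign depends only on the orientations.

\paragraph{3. $p$-adic $L$-functions.}
Let $\hG$ be the narrow ray class group of $F$ of conductor $p^\infty$. For a compact open set $X\subset\hG$, let $\zeta_X(s)$ be the sum of $\Nm(\gb)^{-s}$ over the integral ideals prime to $p$ with class in $X$. By Deligne and Ribet \cite{dr}, for each $g\in\hG$ there is a $\Z_p$-valued measure $\lambda_g$ with
\begin{equation}\label{DR}
 \int_X\Nm^r\,d\lambda_g=\zeta_X(1-r)-\Nm(g)^r\zeta_{g^{-1}X}(1-r),\qquad r\ge1 .
\end{equation}

Suppose $F$ is abelian, with discriminant $D$, narrow class number $h^+$ and group of totally positive units $U^+$. By theorems of Brumer and Leopoldt \cite[\S5.5]{book}, the $p$-adic regulator $R_p(U^+)$ is non-zero, and the $p$-adic zeta function of $F$ has residue
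\begin{equation}\label{residue}
 \pm\frac{h^+R_p(U^+)}{\sqrt D}\prod_{\mathfrak p\mid p}(1-\Nm(\mathfrak p)^{-1})
\end{equation}
at $s=1$.

\paragraph{4. Washington's theorem.}
Let $p\ge5$ and let $\kappa$ be a Dirichlet character of conductor dividing $p$. Among the characters $\chi$ of $3$-power conductor with $\chi\kappa$ odd, all but finitely many have $L(0,\chi\kappa)$ a unit at every prime above $p$ \cite{wash}.

\section{Notation and Background Material}

The construction in this section is a form, in terms of chains, of the topological polylogarithm of Nori \cite{nori} and of Beilinson, Kings and Levin \cite{bkl}.

\paragraph{1. Chains on a torus.}
For a lattice $M\subset V$, let $\hC_j$ be the group of locally finite rational polyhedral $j$-chains in $V_\R$, with coefficients in $R$, which are unchanged on translating by $y$ and multiplying by $e^y$, for all $y\in M$. The homology of $\hC_\bullet$ is that of the torus $V_\R/M$ with local coefficients. It is therefore the Koszul homology of the regular sequence $e^{y_i}-1$, where the $y_i$ are a basis of $M$. So $H_0=K$ and the other groups vanish.

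Let $\varphi$ be a test function which is periodic modulo $M$ and has mean zero. Then
$$
 c_0=\sum_x\varphi(x)e^x[x]
$$
is a boundary. Let $G$ be a group acting linearly on $V$ and preserving $M$ and $\varphi$. By exactness there are equivariant cochains $c_j:G^j\to\hC_j$ with
\begin{equation}\label{zigzag}
 \partial c_j=\delta c_{j-1}\quad(1\le j\le n),\qquad \delta c_n=0,
\end{equation}
where $\delta$ is the homogeneous coboundary. The system $(c_1,\ldots,c_n)$ is unique up to a coboundary in the total complex.

\paragraph{2. The Eisenstein class.}
Let $S$ be the sphere of directions in $V_\R$. The germ at $0$ of a $j$-chain is a $(j-1)$-chain on $S$. By Poincar\'e duality, the germs of the $c_j$ define an equivariant class
$$
 \gs(\varphi)=\sum_k\gs_k(\varphi)\in H^{n-1}_G(S,R\otimes\det).
$$
Its integral over $S$ is $\pm\varphi(0)$, which lies in $R_0$. By the Gysin sequence, for $k\ge1$ the class $\gs_k(\varphi)$ is the pull-back of a unique class
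$$
 E_k(\varphi)\in H^{n-1}(G,R_k\otimes\det).
$$

Shrinking $M$ does not change these classes. Hence they are linear in $\varphi$. They are also compatible with restriction to subgroups and with automorphisms of $V$. In particular, for rational $c>0$, replacing $\varphi(x)$ by $\varphi(x/c)$ multiplies $\gs_k$ by $c^k$.

We may therefore extend $\gs_k$ and $E_k$ linearly to all test functions by
\begin{equation}\label{smooth}
 \gs_k(\varphi)=\frac{\gs_k\big(c^n\varphi(\cdot/c)-\varphi\big)}{c^{n+k}-1},
\end{equation}
the right hand side being independent of the integer $c>1$. For $G=\SL_n(\Z)$ we put $\Eis_k=E_k(1_{\Z^n})$.

\paragraph{3. Integral coefficients.}
Let $\mathscr O$ be the ring of integers of a finite extension of $\Q_p$. Suppose that $\varphi$ has mean zero, takes values in $\mathscr O$, and is supported on a $G$-stable lattice $L\supset M$ with $[L:M]$ prime to $p$. We may then replace $R$ by the ring $\mathscr O[[L\otimes\Z_p]]$ of measures, with $e^x$ the Dirac measure $\delta_x$. The sequence $e^{y_i}-1$ is still regular, with quotient $\mathscr O$, so the construction goes through.

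Taking moments maps this ring to $R$. Thus $\gs_k(\varphi)$ and $E_k(\varphi)$ come from classes with coefficients in $\Hom(\hP_k,\mathscr O)\otimes\det$, where $\hP_k$ is taken with respect to $L$.

\paragraph{4. Cones.}
We next make the cocycle explicit.

\begin{lemma}\label{cones}
Let $\Xi$ be a finite $G$-stable set of finite order characters of $L$, and let $v\in L$ satisfy $\xi(v)\ne1$ for all $\xi\in\Xi$. For $\varphi=\sum_{\xi\in\Xi}\xi1_L$, one may choose the $c_j$ so that the germ of $c_n(g_1,\ldots,g_n)$ has value
$$
 \sum_{\xi\in\Xi}\Phi^Q(\xi;g_1v,\ldots,g_nv)
$$
in each generic direction $Q$. If the characters have order prime to $p$, this also holds with coefficients in measures.
\end{lemma}

\proof
Put $v_i=g_iv$. Let $[x-\Pi]$ be the image of the oriented $j$-cube under $s\mapsto x-\sum s_iv_i$, and set
$$
 c_j(g_1,\ldots,g_j)=(-1)^j\sum_{\xi\in\Xi}\ \prod_{i=1}^j(1-\xi(v_i)e^{v_i})^{-1}\sum_{x\in L}\xi(x)e^x[x-\Pi].
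$$
The denominators are units. In the inner sum, the faces $s_i=1$ contribute $\xi(v_i)e^{v_i}$ times as much as the faces $s_i=0$. This gives (\ref{zigzag}), also for dependent vectors. Evaluating $c_n$ at $\epsilon Q$ gives the formula.
\sq

\paragraph{5. Periods on tori.}
Let $G\cong\Z^{n-1}$ have basis $u_1,\ldots,u_{n-1}$. Suppose it acts with determinant $1$ and preserves the line through a generic vector $Q$. Its fundamental class is
$$
 [G]=\sum_\sigma\sign(\sigma)\,(1,u_{\sigma(1)},u_{\sigma(1)}u_{\sigma(2)},\ldots).
$$
The mean of the values of the germ of $c_n$ at $Q$ and $-Q$ is an $R$-valued cocycle on $G$. For a $G$-invariant polynomial $P$, let $\per_G(\varphi,P)$ be its pairing with $[G]\otimes P$. We extend this to all $\varphi$ by (\ref{smooth}).

If $P$ is a form of degree $k\ge1$, this number is the period of $E_k(\varphi)$. Indeed, the germ of $c_n$ represents the image of $E_k(\varphi)$ under the inclusion of the constant functions on $S$, and taking the mean is an equivariant left inverse of that inclusion.

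In the setting of paragraph 3 with $p$ odd, $P$ may be any continuous invariant function on $L\otimes\Z_p$ with values in $\Z_p$ or $\Z/p^\nu$.

Now let $V=F$, let $G$ be a finite index group of totally positive units, and let $Q$ be a coordinate vector. The coordinate vectors and their negatives are sections of the sphere bundle over $BG$. They are all homotopic, since two sections that are nowhere antipodal are homotopic. So no mean is needed here, and $\per_G$ is given by pulling back $\gs$ along any one of these sections. We have
\begin{equation}\label{period}
 \per_G(\varphi,\Nm^{r-1})=\pm\zeta_G(\varphi,1-r).
\end{equation}
For a non-trivial character of a lattice, this follows from (\ref{shintani}) and Lemma \ref{cones}, after passing to a subgroup of finite index. Such characters span the test functions of mean zero, and (\ref{smooth}) gives the general case.

\section{The primes dividing $J_w$}

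From now on $w=n+k$ is even. When discussing zeta values we take $k=n(r-1)$, so that $w=nr$.

\paragraph{1. The upper bound.}

\begin{proposition}\label{upper}
The periods of $\Eis_k$ for $k\ge1$, and the numbers $\zeta_\go(A,1-r)$ for $r\ge1$, lie in $J_w^{-1}\Z$.
\end{proposition}

\proof
By (\ref{ideal}) and (\ref{period}), the zeta values with $r\ge2$ are periods of $\Eis_k$. So we consider two cases. If $k\ge1$, let $G=\SL(L)$ and $E=E_k$. If $k=0$, let $L=\ga$ and $G=\go^\times_+$, and let $E$ be the pull-back of $\gs_0$ along a coordinate vector.

For $c>1$ prime to $p$, the class
$$
 (c^w-1)E(1_L)=E(c^n1_{cL}-1_L)
$$
is $p$-integral by \S3.3. The least value of $v_p(c^w-1)$ is $v_p(J_w)$ for odd $p$, and $v_2(J_w)+1$ for $p=2$. It remains to gain a factor of $2$ when $c$ is odd.

We have $c^n1_{cL}-1_L=\sum\xi1_L$, summed over the non-trivial characters of $L/cL$. Let $G_\xi\subset G'_\xi$ be the stabilizers of $\xi$ and of the pair $\{\xi,\xi^{-1}\}$. The automorphism $-1$ acts trivially on $R_k\otimes\det$, so $E(\xi1_L)=E(\xi^{-1}1_L)$ on $G_\xi$. It suffices to extend $E(\xi1_L)$ to a $2$-integral class on $G'_\xi$. For then $E(c^n1_{cL}-1_L)$ is twice a sum of corestrictions of such classes, as one checks on a subgroup of finite index.

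Let $\tilde G$ be the stabilizer of $\xi$ in $G\times\{\pm1\}$. It projects isomorphically onto $G'_\xi$. If $k\ge1$, the class $E_k(\xi1_L)$ for the group $\tilde G$ is the required extension.

If $k=0$ and $n\ge4$, then $\tilde G\cong\Z^{n-1}$. The bundle $V_\R$ over $B\tilde G$ is a sum of $n$ copies of a real line bundle pulled back from a circle. The sum of the first two copies is trivial, so it has a nowhere vanishing section. Over $BG_\xi$ this section is homotopic to the third coordinate vector. Pulling back $\gs_0(\xi1_L)$ along it gives the extension.

Finally, for $k=0$ and $n=2$, the inclusion $12\zeta_\go(A,0)\in\Z$ is classical \cite{zagier}.
\sq

\paragraph{2. The cusp.}
Let $G$ be the group of maps $x\mapsto x+x_ny$ with $y\in\Z^{n-1}\times\{0\}$.

\begin{proposition}\label{cusp}
For $k\ge1$, the period of $\Eis_k$ on $[G]\otimes x_n^k$ is $\pm\zeta(1-w)$.
\end{proposition}

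\proof
Let $Q'$ lie in the hyperplane $x_n=0$ and in no other rational hyperplane. Evaluation at $Q=Q'+\eta e_n$, for infinitesimal $\eta>0$, is a $G$-invariant functional on top dimensional chains of $S$. We may therefore use it to compute periods.

Apply Lemma \ref{cones} with $\xi(x)=(-1)^{x_n}$ and $v=e_n$. The cones on the $v_\sigma$ all occur with the same sign, and they tile the cone over a half-open unit cube. This cone has $m^{n-1}$ lattice points at height $m\ge1$. So, up to sign, the period of $E_k(\xi1_{\Z^n})$ is the Abel sum
$$
 \sum_{m\ge1}(-1)^mm^{w-1}=(2^w-1)\zeta(1-w).
$$
On the other hand $\xi1_{\Z^n}=2\cdot1_{L'}-1_{\Z^n}$, where $L'=\Z^{n-1}\times2\Z$. The period of $E_k(1_{L'})$ is $2^{n-1}2^k$ times that of $\Eis_k$. Dividing by $2^w-1$ gives the result.
\sq

\paragraph{3. An order with the largest denominator.}

\begin{proposition}\label{pole}
If $p-1$ divides $w=nr$, there is an order $\go$ of degree $n$ whose principal class satisfies $v_p(\zeta_\go(1,1-r))=-v_p(J_w)$.
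\end{proposition}

\proof
Let $F$ be a real abelian field of degree $n$, with maximal order $\go_F$. Let $U$ be the group of totally positive units congruent to $1$ modulo $p^2$. By \S2.3, the $\Z_p$-module $\Lambda=\Z_p\oplus\Z_p\log U$ is a lattice in $F\otimes\Q_p$.

For large $a$, let $\go_a$ be the order which is maximal away from $p$ and has completion $\go_{a,p}=\Z_p+p^a\Lambda$. Put $U_a=U^{p^a}$. The exponential maps $p^a\Lambda$ onto $1+p^a\Lambda$, so
$$
 \go_{a,p}^\times=\Z_p^\times\,\overline{U_a}.
$$
The non-units of $\go_{a,p}$ form the ideal $p\go_{a-1,p}$.

Let $\hH\subset\hG$ be the image of $\go_{a,p}^\times$, and let $d=[\go_{a,+}^\times:U_a]$. Separating the elements prime to $p$ from the others gives
$$
 d\,\zeta_{\go_a}(1,1-r)=d\,\zeta_\hH(1-r)+p^{k+n-1}\zeta_{U_{a-1}}(1_{\go_{a-1}},1-r).
$$
By Proposition \ref{upper}, the last term lies in $pJ_w^{-1}\Z_p$. By the same proposition, it is now enough to show that $d\,\zeta_\hH(1-r)$ has valuation $-v_p(J_w)$.

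Put $q=p$ for odd $p$, and $q=4$ for $p=2$. Let $\gamma=1+q$, regarded also as an element of $\hH$. Since $\hH$ is the image of $\Z_p^\times$, we have $\Nm^r\equiv1\bmod qw$ on $\hH$. Also $v_p(\gamma^w-1)=v_p(qw)$. Hence (\ref{DR}) gives
\begin{equation}\label{polar}
 \zeta_\hH(1-r)\in\frac{\lambda_\gamma(\hH)}{1-\gamma^w}+\Z_p.
\end{equation}

To find $\lambda_\gamma(\hH)$, let $r_i=2(p-1)p^i$ and let $i\to\infty$. By (\ref{DR}), the numbers $r_i\zeta_X(1-r_i)$ have the same limit for all cosets $X$ of $\hH$. Therefore $\lambda_\gamma(\hH)$ is $n\log\gamma/[\hG:\hH]$ times the residue (\ref{residue}). Now
$$
 [\hG:\hH]=\frac{h^+\,[\go_F:\go_a]}{[U^+:\go^\times_{a,+}]}\cdot
 \frac{\prod_{\mathfrak p\mid p}(1-\Nm(\mathfrak p)^{-1})}{1-p^{-1}},
$$
and so
$$
 d\,\lambda_\gamma(\hH)=\pm(1-p^{-1})\log\gamma\cdot\frac{nR_p(U_a)}{\sqrt D\,[\go_F:\go_a]}.
$$
Up to sign, $nR_p(U_a)$ is the determinant of the conjugates of $1,\log u_1,\ldots,\log u_{n-1}$, where the $u_i$ are a basis of $U_a$. These $n$ elements are a $\Z_p$-basis of $\go_{a,p}$, so the last fraction is a unit. By (\ref{polar}), the valuation of $d\,\zeta_\hH(1-r)$ is
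$$
 v_p(q/p)-v_p(qw)=-1-v_p(w),
$$
as required.
\sq

\section{Non-vanishing modulo $p$}

In this section $p\ge5$ and $\F=\overline{\F}_p$. We write $t=\omega(t)\langle t\rangle$ for the Teichm\"uller decomposition of $t\in\Z_p^\times$. Permutations $\sigma\in S_{n-1}$ are extended by $\sigma(0)=0$ and $\sigma(n)=n$.

\paragraph{1. A family of orders.}
Fix $b\in\Z_p$, an integer $\nu\ge1$, an integer $N>1$ prime to $p$, and $c=(c_1,\ldots,c_{n-1})\in((\Z/N)^\times)^{n-1}$. Choose integers $a_1,\ldots,a_n$ satisfying
$$
 a_i\equiv c_i\bmod N,\quad a_i\equiv0\bmod p^\nu\quad(i<n),
$$
$$
 a_n\equiv b\bmod p^\nu,\qquad a_1\cdots a_n+(-1)^n\equiv N\bmod N^2 .
$$
We also require that $a_n$ is the smallest, and that any two differ by at least $3$. Put
$$
 f(y)=\prod_{i=1}^n(y+a_i)+(-1)^n,\qquad f_b(y)=y^{n-1}(y+b)+(-1)^n.
$$
Thus $f\equiv f_b\bmod p^\nu$.

The polynomial $f$ changes sign on each interval $[-a_i-1,-a_i+1]$, so its roots are real. A monic factor of $f$ in $\Z[y]$ takes values $\pm1$ at the points $-a_i$. These values must be equal, because the $a_i$ differ by at least $3$. So $f$ is irreducible, and $\go=\Z[\theta]=\Z[y]/(f)$ is a totally real order.

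The elements $u_i=\theta+a_i$ are units of norm $1$. Let $G=\Z^{n-1}$ act on $\go$ through $u_1,\ldots,u_{n-1}$; we do not need the action to be faithful. Since $N$ divides $f(0)$ and is prime to $f(0)/N$, the ideal $\ga=(N,\theta)$ divides $\theta\go$. It is therefore invertible, of norm $N$. Put
$$
 \varphi_N=N1_\ga-1_\go=\sum_{\zeta^N=1,\ \zeta\ne1}\xi_\zeta1_\go,
 \qquad \xi_\zeta(g(\theta))=\zeta^{g(0)}\quad(g\in\Z[y]).
$$

Let $\theta_0$ be the root of $f$ near $-a_n$, and let $Q=f(y)/(y-\theta_0)\in\go\otimes\R$. This is a multiple of a coordinate vector. The subgroup $2G$ acts through totally positive units, and its fundamental class maps to an integer multiple of that of $\go_+^\times$. Hence (\ref{ideal}) and (\ref{period}) give
\begin{equation}\label{abczeta}
 \per_G(\varphi_N,\Nm^{r-1})=2^{1-n}e\,\big(N^r\zeta_\go([\ga^{-1}],1-r)-\zeta_\go(1,1-r)\big),
\end{equation}
with an integer $e$ which does not depend on $r$ or $\ga$.

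Take $v=1$. Then $v_{\sigma,j}$ is a monic polynomial of degree $j$ in $\theta$, so $v_\sigma$ is a positively oriented basis of $\go$. Moreover
$$
 v_{\sigma,j}\equiv\theta^j\bmod p^\nu,\qquad
 \xi_\zeta(v_{\sigma,j})=\zeta^{c_{\sigma,j}},\quad\hbox{where }c_{\sigma,j}=c_{\sigma(1)}\cdots c_{\sigma(j)}.
$$
A telescoping sum shows that
$$
 Q=\sum_{j=0}^{n-1}v_{\sigma,j}\prod_{i=j+2}^n(\theta_0+a_{\sigma(i)}).
$$
Here $\theta_0+a_i>0$ for $i<n$, and $\theta_0+a_n$ has sign $(-1)^{n+1}$. So the sign of the $j$-th coordinate of $\pm Q$ depends only on $n$, $j$ and $\pm$. Let $\epsilon_j^\pm$ be $1$ if it is positive and $0$ otherwise.

For $\xi\in\F^\times\setminus\{1\}$, let $\mu(\xi)=(1-\xi\delta_1)^{-1}$, an $\F$-valued measure on $\Z_p$. For a locally constant function $H:\Z_p^n\to\F$, define
$$
 Z(N,c;H)=\frac12\sum_\pm\sum_{\zeta^N=1,\ \zeta\ne1}\sum_\sigma\sign(\sigma)
 \int H\;d\bigotimes_{j=0}^{n-1}\big(\mu(\zeta^{c_{\sigma,j}})-\epsilon_j^\pm\delta_0\big).
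$$
Let $P$ be a continuous $G$-invariant function such that $P(\sum x_jv_{\sigma,j})\equiv H(x)\bmod p$ for all $\sigma$. Then Lemma \ref{cones} gives
\begin{equation}\label{abcsum}
 \per_G(\varphi_N,P)\equiv Z(N,c;H)\bmod p.
\end{equation}

\paragraph{2. Isolating one cone.}
The group $T=(\Z_p^\times)^n$ acts on functions $H$ by scaling the variables. Write $[t]_j$ for the operator which scales $x_j$ by $t$, and $[t]=\prod_j[t]_j$. We identify characters of $\mu_{p-1}$ with $\F$-valued characters of $\Z_p^\times$.

Call $H$ \emph{admissible} if it has a non-zero component under a character $\kappa=(\kappa_0,\ldots,\kappa_{n-1})$ of $\mu_{p-1}^n$ such that
\begin{itemize}
 \item the character $\omega^n\kappa_0\cdots\kappa_{n-1}$ is even and non-trivial;
 \item either $H=1$, or else $\kappa\ne1$ and $H$ vanishes on $p\Z_p^n$.
\end{itemize}

\begin{proposition}\label{main}
Let $H$ be admissible. Let $\rho(t)=1$ for all $t$, or else suppose that $p\nmid n$ and let $\rho(t)=\langle t\rangle^{-1/n}$. Then for some $N$ prime to $p$, the function $c\mapsto Z(N,c;[\rho(N)]H)$ is not constant.
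\end{proposition}

\proof
Let $\hM=\F[T]H$. This space is finite dimensional, and is the direct sum of its components $\hM_{\kappa'}$ under $\mu_{p-1}^n$. On each component the pro-$p$ part of $T$ acts unipotently. In particular $\hM_\kappa$ contains a non-zero $T$-eigenvector $H'$.

For a non-trivial $\F$-valued character $\chi$ modulo $d$, where $p\nmid d$, put
$$
 m_d(\chi)=\sum_{y\in(\Z/d)^\times}\chi(y)\mu(\zeta_d^y),
$$
with $\zeta_d$ a primitive $d$-th root of unity.

\medskip\noindent
\underline{Step 1.} \emph{Choice of characters.}
Let $f_{j,0}$ be the Dirichlet character $\kappa_j$ regarded as a function on $\Z_p$; it is the constant $1$ if $\kappa_j$ is trivial. Let $f_{j,a}(x)=f_{j,0}(x/p^a)$, extended by zero outside $p^a\Z_p$. These functions, for $a\ge0$, are a basis of the locally constant $\kappa_j$-eigenfunctions. So we may write
$$
 H'=\sum_a\beta_a\prod_jf_{j,a_j}(x_j),\qquad\hbox{and put}\quad B(X)=\sum_a\beta_aX_0^{a_0}\cdots X_{n-1}^{a_{n-1}}.
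$$

We claim that $X_0\cdots X_{n-1}-1$ does not divide $B$. This is clear if $H=1$. In the other case, divisibility would give $H'(x)=H_0(x/p)-H_0(x)$ for a non-zero $\kappa$-eigenfunction $H_0$ on $\Z_p^n$. Since $H'$ vanishes on $p\Z_p^n$, we would have $H_0(px)=H_0(x)$. Then $H_0$ would be constant, contradicting $\kappa\ne1$.

If $\chi$ is primitive modulo $3^{m'}$, then $\int f_{j,a}\,dm_{3^{m'}}(\chi)$ is a Gauss sum times the Abel sum of $\sum_{y\ge1}f_{j,a}(y)\chi^{-1}(y)$, reduced modulo $p$. This Abel sum is $\chi(p)^{-a}L(0,\chi^{-1}\kappa_j)$. For $m\ge m'$, the measure $m_{3^m}(\chi)$ is a non-zero multiple of the dilation of $m_{3^{m'}}(\chi)$ by $3^{m-m'}$. Hence, for non-trivial characters $\chi_j$ modulo $3^m$, the integral $\int H'\,d\bigotimes_jm_{3^m}(\chi_j)$ is a non-zero multiple of
\begin{equation}\label{product}
 B\big(\chi_0(p)^{-1},\ldots,\chi_{n-1}(p)^{-1}\big)\prod_jL(0,\chi_j^{-1}\kappa_j).
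\end{equation}

We choose characters $\psi_1,\ldots,\psi_{n-1}$ of conductors $3^{m_1},\ldots,3^{m_{n-1}}$, with $2\le m_1<\cdots<m_{n-1}=m$. Put $\psi_0=\psi_n=1$ and
$$
 \chi_{\sigma,j}=\psi_{\sigma(j)}/\psi_{\sigma(j+1)},\qquad \chi_j=\psi_j/\psi_{j+1}\qquad(0\le j\le n-1).
$$
These characters are non-trivial. Since $\omega^n\prod\kappa_j$ is even, the parities of the $\psi_i$ can be chosen to make every $\chi_j^{-1}\kappa_j$ odd. By \S2.4, the $L$-values in (\ref{product}) are then non-zero once $m_1$ is large.

By the claim, the first factor of (\ref{product}) is a non-zero Laurent polynomial in $\psi_1(p),\ldots,\psi_{n-1}(p)$. The order of $\psi_i(p)$ tends to infinity with $m_i$. Choosing the $m_i$ large in succession, we obtain
\begin{equation}\label{nonzero}
 \int H'\;d\bigotimes_jm_{3^m}(\chi_j)\ne0.
\end{equation}
As the conductors increase strictly, the characters $\prod\psi_i^{e_i}$ with $e_i\in\{-1,0,1\}$ are distinct.

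\medskip\noindent
\underline{Step 2.} \emph{The Fourier transform in $c$.}
For a prime $\ell\nmid3p$, define an operator on $\hM$ by
$$
 D_\sigma(\ell)=[\rho(\ell)]\Big(\prod_{j=0}^{n-1}\big(\ell\chi_{\sigma,j}(\ell)^{-1}[\ell]_j-1\big)+(\ell-1)^{n-1}\Big).
$$
Let $N=3^m\ell_1\cdots\ell_s$ with distinct primes $\ell_i\nmid 3p$, and put $H^*=[\rho(3^m)]H$. We claim that
\begin{equation}\label{fourier}
\begin{split}
 \sum_c\prod_i\psi_i(c_i)\,&Z(N,c;[\rho(N)]H)\\
 &=\sum_\sigma\sign(\sigma)\int D_\sigma(\ell_1)\cdots D_\sigma(\ell_s)H^*\;d\bigotimes_jm_{3^m}(\chi_{\sigma,j}).
\end{split}
\end{equation}

To see this, group the terms of $Z$ by the order $d$ of $\zeta$. Those with $3^m\nmid d$ vanish on summing over $c_{n-1}$, since $\psi_{n-1}$ is primitive. For the others, each prime $\ell_i\nmid d$ contributes a factor $(\ell_i-1)^{n-1}$.

Write $\zeta=\zeta_d^{y_0}$ and $y_j=y_0c_{\sigma,j}$. Then $y_0,\ldots,y_{n-1}$ run independently over $(\Z/d)^\times$, and
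$$
 \prod_i\psi_i(c_i)=\prod_j\chi_{\sigma,j}(y_j).
$$
The terms in $\delta_0$ drop out because the $\chi_{\sigma,j}$ are non-trivial. We are left with the measure $\bigotimes_jm_d(\chi_{\sigma,j})$. This does not depend on the choice of $\zeta_d$, as $\prod_j\chi_{\sigma,j}=1$.

Finally, the identity $\sum_{\eta^\ell=1}(1-\eta X)^{-1}=\ell(1-X^\ell)^{-1}$ gives
$$
 m_{d\ell}(\chi)=\big(\ell\chi(\ell)^{-1}[\ell]_*-1\big)m_d(\chi)\qquad(\ell\nmid d),
$$
for $\zeta_{d\ell}=\zeta_d\zeta_\ell$. Summing over $d$ proves (\ref{fourier}).

Suppose now that the proposition is false. Then (\ref{fourier}) is zero for all such $N$. Let $\hA$ be the commutative unital algebra generated by the operators $(D_\sigma(\ell))_\sigma$ on $\bigoplus_\sigma\hM$. Each generator depends only on $\ell$ modulo $3^m$ and a power of $p$. By Dirichlet's theorem, repeated factors are therefore allowed in (\ref{fourier}). So the functional
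$$
 I((H_\sigma)_\sigma)=\sum_\sigma\sign(\sigma)\int H_\sigma\;d\bigotimes_jm_{3^m}(\chi_{\sigma,j})
$$
vanishes on $\hA\cdot(H^*,\ldots,H^*)$.

\medskip\noindent
\underline{Step 3.} \emph{Separation of eigenvalues.}
On the summand $\hM_{\kappa'}$ in position $\sigma$, the operator $D_\sigma(\ell)$ has a single eigenvalue. Let $t$ be the class of $\ell$ modulo $p$, and $z_i=\psi_i(\ell)^{-1}$, so that $z_0=z_n=1$. The eigenvalue is $(t-1)^{n-1}$ plus
$$
 W_{\sigma,\kappa',t}(z)=\prod_{j=0}^{n-1}\Big(t\kappa'_j(t)\frac{z_{\sigma(j)}}{z_{\sigma(j+1)}}-1\Big).
$$
We claim that if $(\sigma,\kappa')$ and $({\rm id},\kappa)$ give the same eigenvalue for all $\ell$, then they are equal.

Each $z_i$ occurs in $W$ with exponents in $\{-1,0,1\}$. By Step 1 and independence of characters, $W_{\sigma,\kappa',t}=W_{{\rm id},\kappa,t}$ as Laurent polynomials in $z$, for every $t\in\F_p^\times$. If $n=2$, the coefficients of $z_1^{\pm1}$ give $\kappa'=\kappa$.

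Let $n\ge3$. The factors of $W$ are irreducible. They correspond to the $n$ edges of the cycle $0,\sigma(1),\ldots,\sigma(n-1),0$. By unique factorization, $\sigma$ is the identity or the reversal $j\mapsto n-j$. In the first case, matching the factors gives $\kappa'=\kappa$.

In the second case, write $\eta_j-1$ for the factors of $W_{{\rm id},\kappa,t}$. The factors of $W_{\sigma,\kappa',t}$ must then be the $\eta_j^{-1}-1$. The ratio of the two products is
$$
 \prod_j(-\eta_j^{-1})=(-1)^n\,t^{-n}\prod_j\kappa_j(t)^{-1}.
$$
This must equal $1$ for all $t$. Taking $t=1$ shows that $n$ is even, and then $\omega^n\prod\kappa_j$ is trivial. This contradicts admissibility, and proves the claim.

It follows that $\hA$ contains the projection onto the summand $\hM_\kappa$ in position ${\rm id}$.

\medskip\noindent
\underline{Step 4.} \emph{Conclusion.}
We show that the image of $\hA$ in the endomorphisms of this summand contains the image of $T$. Fix $\ell$ modulo a high power of $p$, and let it vary modulo $3^m$. For non-empty proper subsets $J$ of $\{0,\ldots,n-1\}$, the characters $\prod_{j\in J}\chi_j$ are distinct and non-trivial. Taking Fourier coefficients of $D_{\rm id}(\ell)$, we find that the image of $\hA$ contains
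$$
 [\rho(\ell)]\prod_{j\in J}[\ell]_j\qquad\hbox{and}\qquad
 [\rho(\ell)]\big((-1)^n+\ell^n[\ell]+(\ell-1)^{n-1}\big).
$$
It therefore suffices to show that it contains $[\rho(\ell)]$. There is nothing to prove if $\rho=1$. If $n\ge3$, use $J=\{0\}$, $\{1\}$ and $\{0,1\}$.

If $n=2$ and $\rho\ne1$, take $\ell$ close to $-u$, with $u\in1+p\Z_p$. The second operator above is then $\tau-\tau^{-1}$, where $\tau=[u^{1/2}]=[\rho(u)]^{-1}$. As $\tau$ is unipotent and $p$ is odd, $\tau$ is a polynomial in $\tau-\tau^{-1}$.

The $\kappa$-component of $H^*$ generates $\hM_\kappa$ under $T$. So $I$ vanishes on the whole summand $\hM_\kappa$ in position ${\rm id}$. This contradicts (\ref{nonzero}).
\sq

\paragraph{3. Proof of Theorem \ref{zeta}.}
By Propositions \ref{upper} and \ref{pole}, it remains to show that if $p-1\nmid nr$, then some value $\zeta_\go(A,1-r)$ is prime to $p$. Note that such a prime is at least $5$.

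Take $b=-1-(-1)^n$. Then $f_b(1)=0$, while $f_b(-1)$ is $4$ or $-2$. Let $\Nm_b(x)$ be the norm of $\sum x_jy^j$ in $\Z_p[y]/(f_b)$, and put $H=\Nm_b^{r-1}\bmod p$.

Every character $\kappa$ occurring in $H$ has $\omega^n\prod\kappa_j=\omega^{nr}$. If $r=1$ then $H=1$. If $r\ge2$ then $H$ vanishes on $p\Z_p^n$ and at $(-1,1,0,\ldots,0)$, but not at $(1,1,0,\ldots,0)$. So some $\kappa\ne1$ occurs. In both cases $H$ is admissible.

By Proposition \ref{main} with $\rho=1$, there are $N$ and $c$ with $Z(N,c;H)\ne0$. By (\ref{abczeta}) and (\ref{abcsum}), one of $\zeta_\go([\ga^{-1}],1-r)$ and $\zeta_\go(1,1-r)$ is prime to $p$.
\sq

\paragraph{4. Proof of Theorem \ref{harder}.}
By Propositions \ref{upper} and \ref{cusp}, we need only consider primes with $p-1\nmid w$. Suppose that every period of $\Eis_k$ is divisible by such a prime. By the universal coefficient theorem, $\Eis_k$ is $p$ times the image of a class with coefficients in $\Hom(\hP_k,\Z_p)$.

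Keep $b=-1-(-1)^n$, and let $P=(x_0+\cdots+x_{n-1})^k$. As in paragraph 3, $H=P\bmod p$ is admissible. Fix $N$ and $c$ with $Z(N,c;H)\ne0$.

For each $\nu$, form the order $\go$ of paragraph 1 and identify it with $\Z^n$ by the basis $\theta^j$. Then $\ga$ is the lattice $x_0\equiv0\bmod N$, and its stabilizer $\Gamma\subset\SL_n(\Z)$ does not depend on $\nu$. Let
$$
 E\in H^{n-1}(\Gamma,\Hom(\hP_k,\Z_p))
$$
be the integral class attached to $\varphi_N$ in \S3.3. Rationally it equals $NE_k(1_\ga)-\Eis_k$. The class $E_k(1_\ga)$ is a conjugate of $\Eis_k$, and $\ga\otimes\Z_p=\Z_p^n$. Hence $E=pE'+E''$, with $E'$ integral and $E''$ killed by some power $p^{\nu_0}$. Take $\nu>\nu_0$.

Since $f(1)\equiv0\bmod p^\nu$, the map $\theta\mapsto1$ is a ring homomorphism $\go\to\Z/p^\nu$. It sends each of $u_1,\ldots,u_{n-1}$ to $1$. So $P$ is $G$-invariant modulo $p^\nu$, and $[G]\otimes P$ is a cycle for $\Gamma$ modulo $p^\nu$.

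The pairings of this cycle with $pE'$ and with $E''$ both lie in $p\Z/p^\nu\Z$. But by (\ref{abcsum}) its pairing with $E$ is a unit. This is a contradiction.

The second statement of the theorem follows from the first by the universal coefficient theorem.
\sq

\paragraph{5. Proof of Theorem \ref{kummer}.}
Suppose that $h(\Z_p)\subset\Z_p$, and let $c>1$ be prime to $p$. Integrate $h(\Nm(x)/\Nm(\ga))$ against the measure valued class of $c^n1_{c\ga}-1_\ga$. This shows that
$$
 \sum b_r(c^{nr}-1)\zeta_\go(A,1-r)\in\Z_p .
$$
Let $c$ be $p$-adically close to a generator of $\mu_{p-1}$. All the factors $c^{nr}-1$ are then close to the same unit, and the required congruence follows.

For the converse, suppose that the sums are integral but $h$ is not. After multiplying by a power of $p$, we may assume that $h(\Z_p)\subset\Z_p$, that $h\not\equiv0\bmod p$, and that
\begin{equation}\label{hyp}
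 \sum b_r\zeta_\go(A,1-r)\in p\Z_p\quad\hbox{for all $\go$ and $A$.}
\end{equation}

Since $p-1\nmid n$, there is a $y_0\in\mu_{p-1}$ with $y_0^n\not\equiv(-1)^n(n-1)\bmod p$. Choose $b$ so that $f_b(y_0)=0$. Then
$$
 y_0f_b'(y_0)=y_0^n-(-1)^n(n-1),
$$
so $y_0$ is a simple root modulo $p$. Put $H=h\circ\Nm_b\bmod p$ and $\rho(t)=\langle t\rangle^{-1/n}$.

We first show that $Z(N,c;[\rho(N)]H)$ is independent of $c$. Take $\nu$ large. Fix $N'>1$ prime to $N$ with $N'\equiv N\bmod p^\nu$, and fix a parameter $c'$ modulo $N'$. Given $c$, form the order of paragraph 1 for the modulus $NN'$ and the parameter $(c,c')$. It has invertible ideals $(N,\theta)$ and $(N',\theta)$, and (\ref{abczeta}) and (\ref{abcsum}) hold for both.

Let $P(x)=h(\Nm(x)/N)$. In the difference $\per_G(\varphi_N,P)-\per_G(\varphi_{N'},P)$, the terms from the principal class cancel. What is left is divisible by $p$, by (\ref{hyp}) and the choice of $N'$. In the coordinates $v_\sigma$, the function $P$ reduces to $\omega(N)^{1-r_0}[\rho(N)]H$. Hence
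$$
 Z(N,c;[\rho(N)]H)=Z(N',c';[\rho(N)]H),
$$
and the right hand side does not depend on $c$.

Next we replace $H$ by an admissible function. The restriction of $\mu(\xi)$ to $p\Z_p$ is the dilation of $\mu(\xi^p)$ by $p$. So $Z$ is unchanged when a function $H_0(x)$ is replaced by $H_0(x/p)$. As $h(0)=0$, the function $H$ vanishes near $0$. We may therefore replace $H$ by the function $H^\flat$ which vanishes on $p\Z_p^n$ and equals $\tilde h\circ\Nm_b$ elsewhere, where
$$
 \tilde h(y)=\sum_{i\ge0}h(p^{ni}y)\bmod p.
$$
We have $\tilde h(0)=0$, and $\tilde h\ne0$ because $h(y)\equiv\tilde h(y)-\tilde h(p^ny)$. Also $\tilde h$ is an eigenfunction of $\mu_{p-1}$.

Suppose that $H^\flat$ is invariant under $\mu_{p-1}^n$. One of $f_b(1)$ and $f_b(-1)$ is a unit; say $f_b(s)$ is a unit, with $s=\pm1$. Let $\tau\in\mu_{p-1}^n$ multiply $x_0$ by $s/y_0$, so that it takes the element $y-y_0$ to $y-s$.

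For $z\in\Z_p^\times$, the element $z(y-y_0)$ has norm $0$. Hence $\tilde h$ vanishes at the norm of $z(y-s)$, which is $(-z)^nf_b(s)$. Since $p\nmid n$, these norms fill a residue class modulo $p$. So $\tilde h$ vanishes on $\Z_p^\times$.

For $z\in\Z_p$, the image of $y-y_0-pz$ under $\tau$ has unit norm. Hence $\tilde h$ vanishes at $(-1)^nf_b(y_0+pz)$. By Hensel's lemma these numbers fill $p\Z_p$. So $\tilde h=0$, a contradiction.

Thus some $\kappa\ne1$ occurs in $H^\flat$, and it satisfies $\omega^n\prod\kappa_j=\omega^{nr_0}$. So $H^\flat$ is admissible, and we have contradicted Proposition \ref{main}.
\sq

\section{Comparison with previous results}

\paragraph{1.}
The top component $c_n$ in Lemma \ref{cones} is the Solomon--Hu pairing of a cone with a test function, as in \cite{hill}. Hill decides which faces belong to a cone by perturbing its generators. We perturb the point instead, following Charollois, Dasgupta and Greenberg \cite{cdg}. The twist by characters $\xi$ goes back to Shintani and Cassou-Nogu\`es \cite{shintani,cn}. A comparison between the polylogarithm and Shintani classes on unit groups is given in \cite{bezerra}.

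\paragraph{2.}
The sum of $1_{L'}$ over the sublattices $L'$ of prime index $\ell$ in $L$ is
$$
 (1+\ell+\cdots+\ell^{n-2})1_L+\ell^{n-1}1_{\ell L}.
$$
So $\Eis_k$ is an eigenclass of the corresponding Hecke operator, with eigenvalue $1+\ell+\cdots+\ell^{n-2}+\ell^{w-1}$. For $n=2$, this and Proposition \ref{cusp} identify $\pm\Eis_k/\zeta(1-w)$ with Harder's class. We thus obtain a new proof of his theorem.

The proofs in \cite{bs,bs2} use ordinary homology, which they show to be generated by hyperbolic cycles. Our argument needs no such generation theorem. The use of twisted $L$-values and Washington's theorem to control Eisenstein periods is due to Stevens \cite{stevens} for $n=2$, where only one cone occurs. The additional ingredient here is the separation of the $(n-1)!$ cones in Proposition \ref{main}.

As examples with $n>2$, the class $\Eis_9/\zeta(-11)$ on $\SL_3(\Z)$ has denominator $691$. The values $\zeta_\go(A,-1)$ of totally real cubic orders generate $\frac1{252}\Z$, and the values $\zeta_\go(A,0)$ of totally real quartic orders generate $\frac1{120}\Z$.

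\paragraph{3.}
For maximal orders, upper bounds of the kind in Proposition \ref{upper}, and the ``if'' part of Theorem \ref{kummer}, come from \cite{cn,dr}. As in \cite{bs}, our lower bounds are taken over all orders. We have not shown that maximal orders alone attain them. Nor have we proved Theorem \ref{kummer} when $p\mid n$, or on the branches where $p-1\mid nr_0$.

\begin{thebibliography}{99}

\bibitem{abc}
N. C. Ankeny, R. Brauer and S. Chowla,
``A note on the class-numbers of algebraic number fields'',
\emph{Amer. J. Math.} 78 (1956), 51--61.

\bibitem{bkl}
A. Beilinson, G. Kings and A. Levin,
``Topological polylogarithms and $p$-adic interpolation of $L$-values of totally real fields'',
\emph{Math. Ann.} 371 (2018), 1449--1495.

\bibitem{bs}
H. Bekki and R. Sakamoto,
``Harder's denominator problem for $\SL_2(\Z)$ and its applications'',
\emph{Essent. Number Theory} 4 (2025), 251--326.

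\bibitem{bs2}
H. Bekki and R. Sakamoto,
``$p$-ordinary part of hyperbolic cycles on modular curves'',
arXiv:2603.21945.

\bibitem{cn}
P. Cassou-Nogu\`es,
``Valeurs aux entiers n\'egatifs des fonctions z\^eta et fonctions z\^eta $p$-adiques'',
\emph{Invent. Math.} 51 (1979), 29--59.

\bibitem{cdg}
P. Charollois, S. Dasgupta and M. Greenberg,
``Integral Eisenstein cocycles on $\GL_n$, II: Shintani's method'',
\emph{Comment. Math. Helv.} 90 (2015), 435--477.

\bibitem{dr}
P. Deligne and K. Ribet,
``Values of abelian $L$-functions at negative integers over totally real fields'',
\emph{Invent. Math.} 59 (1980), 227--286.

\bibitem{ddf}
F. Diaz y Diaz and E. Friedman,
``Signed fundamental domains for totally real number fields'',
\emph{Proc. London Math. Soc.} 108 (2014), 965--988.

\bibitem{harder}
G. Harder,
\emph{Cohomology of Arithmetic Groups},
Springer Monographs in Mathematics, 2025.

\bibitem{hill}
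R. Hill,
``Shintani cocycles on $\GL_n$'',
arXiv:0708.0114.

\bibitem{bezerra}
J. de Mello Bezerra,
``Shintani cocycle decomposition of topological polylogarithms for totally real fields'',
arXiv:2610.32363.

\bibitem{nori}
M. Nori,
``Some Eisenstein cohomology classes for the integral unimodular group'',
in \emph{Proceedings of the ICM (Z\"urich, 1994)}, Birkh\"auser, 1995, 690--696.

\bibitem{sczech}
R. Sczech,
``Eisenstein group cocycles for $\GL_n$ and values of $L$-functions'',
\emph{Invent. Math.} 113 (1993), 581--616.

\bibitem{shintani}
T. Shintani,
``On evaluation of zeta functions of totally real algebraic number fields at non-positive integers'',
\emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 23 (1976), 393--417.

\bibitem{sol}
D. Solomon,
``Algebraic properties of Shintani's generating functions: Dedekind sums and cocycles on ${\rm PGL}_2(\Q)$'',
\emph{Compositio Math.} 112 (1998), 333--362.

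\bibitem{stevens}
G. Stevens,
``The cuspidal group and special values of $L$-functions'',
\emph{Trans. Amer. Math. Soc.} 291 (1985), 519--550.

\bibitem{wash}
L. Washington,
``The non-$p$-part of the class number in a cyclotomic $\Z_p$-extension'',
\emph{Invent. Math.} 49 (1978), 87--97.

\bibitem{book}
L. Washington,
\emph{Introduction to Cyclotomic Fields}, 2nd edition,
Springer, 1997.

\bibitem{zagier}
D. Zagier,
``Valeurs des fonctions z\^eta des corps quadratiques r\'eels aux entiers n\'egatifs'',
\emph{Ast\'erisque} 41--42 (1977), 135--151.

\end{thebibliography}
\end{document}
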